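\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\db}{\overline{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE Eigenvalue Growth and Finite Type\smallskip}

{\LARGE for the $\db$-Neumann Problem\smallskip}

{\LARGE on Weakly Pseudoconvex Domains\footnote{\textbf{Mathematics Subject Classification (2020):} Primary: 32W05, 35P20; Secondary: 32T25, 47B35.}}

\vspace{0.4in}

\textbf{Abstract}
\end{center}

We show that the spectrum of the $\db$-Neumann Laplacian detects finite type on an \emph{arbitrary} smoothly bounded pseudoconvex domain in $\C^n$: the eigenvalue counting function on $(0,q)$ forms grows at most polynomially if and only if the boundary is of finite $q$-type. S.~Fu proved this in $\C^2$, and for $q=n-1$. We also bound the order of growth from below in terms of the type and the Levi rank at a single point, and the bound is attained in every dimension and degree. A related argument characterizes finite type by the Schatten class membership of Hankel operators. The test forms are built from R.~M.~Range's non-holomorphic modification of the Levi polynomial, whose cubic correction term leads to the optimal exponent.

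\section{Introduction}

On a smoothly bounded pseudoconvex domain $D\subset\C^n$, $n\ge2$, subellipticity of the $\db$-Neumann problem is governed by the order of contact of $bD$ with complex varieties. Let us fix $1\le q\le n-1$. We denote by $\square_q$ the self-adjoint operator on $L^2_{(0,q)}(D)$ associated to the form
\[
Q(u)=\|\db u\|^2+\|\db^{\ast}u\|^2,
\]
and by $N_q$ its inverse. (See [19] for the basic theory.) Let $r$ be a defining function, and let $V$ be a germ of a variety of pure dimension $q$ at $P\in bD$. A generic affine subspace $S$ of dimension $n-q+1$ through $P$ cuts $V$ in finitely many curves $c$. The largest of the ratios $\nu(r\circ c)/\nu(c-P)$ of orders of vanishing is the same for all $S$ in an open dense set. The supremum of this number over all $V$ is D.~Catlin's $q$-type, which we denote by $\tau_q(P)$. For $q=1$ it is the type of J.~D'Angelo [5]. By Catlin's theorem ([2], [3]), a subelliptic estimate $\|u\|_\varepsilon^2\le CQ(u)$ holds for some $\varepsilon>0$ if and only if $\tau_q(P)<\infty$ for all $P\in bD$.

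Let $\Pi_\lambda$ be the spectral projection of $\square_q$ for the interval $[0,\lambda]$, and let $\cN_q(\lambda)\le\infty$ be its rank. On strictly pseudoconvex domains $\cN_q(\lambda)\sim c\lambda^n$, by work of G.~M\'etivier [16]. More generally, a subelliptic estimate and the min-max principle give $\cN_q(\lambda)=O(\lambda^{n/\varepsilon})$. S.~Fu [8] took up the converse question, whether one can ``hear'' finite type. He proved that in $\C^2$ polynomial growth of $\cN_1$ is equivalent to finite type, and that in $\C^n$ polynomial growth of $\cN_q$ implies finite $(n-1)$-type. To our knowledge the question has remained open for $q<n-1$, and thus for D'Angelo's type in every dimension $n\ge3$. In these cases a variety with high order of contact says little about the boundary in the other $n-q-1$ complex tangential directions. Moreover, in general there are no holomorphic support functions with which to localize test forms ([14]).

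R.~M.~Range ([17], [18]) introduced a substitute for such functions. He added the term $K|\zeta-z|^3$ to the Levi polynomial, and obtained a non-holomorphic support function which is bounded below in terms of the Levi form on any weakly pseudoconvex domain. His aim was pointwise estimates for $\db$. (Bounded solvability has since been shown to fail on some domains of finite type [6].) In this paper we use his function to count eigenvalues. Let $\kappa(P)$ be the rank of the Levi form at $P$. For a bounded function $\psi$, the Hankel operator $H_\psi$ sends $g$ in the Bergman space $A^2(D)$ to the component of $\psi g$ orthogonal to $A^2(D)$.\medskip

\textbf{Main Theorem.} \emph{Let $D\subset\subset\C^n$ be pseudoconvex with $C^\infty$ boundary, and let $1\le q\le n-1$.}

\emph{1) $\cN_q(\lambda)$ has at most polynomial growth if and only if $\tau_q(P)<\infty$ for all $P\in bD$.}

\emph{2) For every $P\in bD$, of finite or infinite type, one has}
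\[
\liminf_{\lambda\to\infty}\frac{\log\cN_q(\lambda)}{\log\lambda}\ \ge\ \kappa(P)+\frac{\tau_q(P)+2}{4}.
\]

\emph{3) For all $n$ and $q$ and every integer $m\ge2q+1$ there are such a domain and a point $P$ with $\tau_q(P)=2m$ for which equality holds in 2).}

\emph{Furthermore, $H_{\overline{z_1}},\dots,H_{\overline{z_n}}$ all belong to a Schatten class $S_p$ with $p<\infty$ if and only if $\tau_1(P)<\infty$ for all $P\in bD$.}\medskip

Note that a polynomial bound for $\cN_q$ along a single sequence $\lambda_j\to\infty$ therefore already implies a subelliptic estimate. Since the spectrum also detects pseudoconvexity ([9]), a smoothly bounded domain is pseudoconvex of finite type exactly when $\cN_1,\dots,\cN_{n-1}$ all grow at most polynomially. The influence of the type on Schatten class Hankel operators was studied earlier on special classes of finite type domains in [15].

Let us indicate where the exponent in 2) comes from. Suppose a complex manifold of radius $\rho$ lies within $\delta=\rho^T$ of $bD$. We show that pseudoconvexity produces such a manifold through \emph{every} boundary point within $s=\delta^{1/2}/\rho$ of its center. Range's estimate yields holomorphic functions which separate about $(s/\delta)(s^2/\delta)^{\kappa}$ of these points, provided $s$ is smaller than $\delta^{1/3}$. This means $T>6$; for smaller $T$ the classical Weyl bound suffices. A quadratic correction term would only reach the radius $\delta^{1/2}$, which is enough for 1) but not for 2). Each separated point then accounts for one eigenvalue of size at most about $\rho^{-2}$. The norms of our functions are known only up to powers of $\delta$, and finite propagation speed absorbs these powers.

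Testing the $\db$-equation by Stokes' theorem on manifolds close to $bD$ is Catlin's method [2]. The idea of getting many test forms by moving in the real tangential direction transverse to the complex tangent space comes from [8].

\section{The Support Function}

We write $A\lesssim A'$ if $A\le CA'$ with a constant that is independent of the small parameters $\rho,\delta$ and of the points involved. Fix $P\in bD$ and a vector $e$ which points into $D$ at $P$, such that $ie$ is tangent to $bD$ at $P$. On a small ball $U$ centered at $P$ we define $r$ by the condition $z+r(z)e\in bD$. Then $r$ is a local defining function, and
\begin{equation}
r(z+te)=r(z)-t\quad(t\in\mathbb{R}),\qquad dr(P)(\omega e)=-\re\omega\quad(\omega\in\C).\label{r}
\end{equation}
Let $\cL(z;v)=\sum r_{j\bar k}(z)v_j\overline{v_k}$, and define its tangential part by
\[
\cL^t(z;v)=\cL\Big(z;\,v-\frac{\partial r(z)v}{\partial r(z)e}\,e\Big).
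\]
All level surfaces of $r$ are translates of $bD$, so $\cL^t\ge0$ on $U\times\C^n$. Adding a multiple of $e$ to $v$ does not change $\cL^t(z;v)$, and
\begin{equation}
\cL(z;v)=\cL^t(z;v)+O(|v|\,|\partial r(z)v|).\label{tan}
\end{equation}
The Levi polynomial and Range's support function are
\begin{align*}
F(\zeta,z)&=\sum_j r_j(\zeta)(\zeta_j-z_j)-\frac12\sum_{j,k}r_{jk}(\zeta)(\zeta_j-z_j)(\zeta_k-z_k),\\
\Phi(\zeta,z)&=F(\zeta,z)+K|\zeta-z|^3 .
\end{align*}
We need the following form of Theorem 3 in [17], and we recall its proof.

\begin{lemma}
If $K$ is large and $U$ is small, then for $\zeta\in bD\cap U$ and $z\in\overline D\cap U$
\begin{equation}
2\re\Phi+|\Phi|\ge|r(z)|+\cL^t(\zeta;\zeta-z)+|\zeta-z|^3.\label{range}
\end{equation}
If moreover $|\zeta-z|\le R=(\delta/4K)^{1/3}$, then
\begin{equation}
|F(\zeta,z)+\delta|\ge\tfrac14(|\Phi(\zeta,z)|+\delta).\label{F}
\end{equation}
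\end{lemma}

\emph{Proof.} Let $v=\zeta-z$. By Taylor's formula, $2\re F=|r(z)|+\cL(\zeta;v)+O(|v|^3)$. Since $\partial r(\zeta)v=F+O(|v|^2)$, equation (\ref{tan}) gives
\[
2\re\Phi\ge|r(z)|+\cL^t(\zeta;v)+(2K-C)|v|^3-C|v||F|.
\]
Take $K\ge C+1$, and $U$ so small that $C|v|\le1$. Then (\ref{range}) follows from $|F|\le|\Phi|+K|v|^3$. In particular $\re\Phi\ge-|\Phi|/2$, so that $|\Phi+\delta|\ge(|\Phi|+\delta)/2$. This implies (\ref{F}), because $|\Phi-F|\le\delta/4$ for $|v|\le R$. $\blacksquare$\medskip

Slightly below the scale $\delta^{1/3}$ one can now pass to global holomorphic functions, at a cost which is polynomial in $1/\delta$.

\begin{proposition}\label{peak}
Let $1/3<a<1$ and $M\in\mathbb{N}$. There is $B$ such that for all small $\delta$ and all $\zeta\in bD$ near $P$ there exists $g_\zeta\in A^2(D)$ with $\|g_\zeta\|\le\delta^{-B}$ and
\[
\Big|g_\zeta(z)-\Big(\frac{\delta}{F(\zeta,z)+\delta}\Big)^M\Big|\le\delta^M\quad\text{if }|z-\zeta|\le3\delta^a\text{ and }r(z)\le-\delta .
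\]
\end{proposition}

\emph{Proof.} Let $f=\chi(|z-\zeta|/R)\,\delta^M(F+\delta)^{-M}$, where $\chi$ is smooth, equal to $1$ on $[0,1/2]$ and supported in $[0,1)$. By (\ref{F}), both $f$ and $\db f$ are bounded in $L^2(D)$ uniformly in $\delta$, and $\db f=0$ for $|z-\zeta|<R/2$. We apply H\"ormander's theorem [13] with the plurisubharmonic weight $k\log(|z-\zeta|^2+\delta^{2a})$. It gives $u$ with $\db u=\db f$ and
\[
\int_D|u|^2\,(|z-\zeta|^2+\delta^{2a})^{-k}\,dV\le C_kR^{-2k}.
\]
Hence $g_\zeta=f-u$ is holomorphic and $\|g_\zeta\|\lesssim R^{-k}$. If $z$ is as in the statement, $u$ is holomorphic on a ball in $D$ with center $z$ and radius comparable to $\delta$. The mean value inequality gives $|u(z)|\lesssim\delta^{-n}(\delta^a/R)^k$. Since $a>1/3$, it remains to choose $k$ large. $\blacksquare$

\section{Complex Manifolds Close to the Boundary}

In sections 3--6 we fix $P\in bD$ and a real number $T$ with $6<T<\tau_q(P)$. For small $\rho>0$ we set
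\begin{equation}
\delta=\rho^T,\qquad s=\delta^{1/2}/\rho=\delta^{a},\qquad a=\frac12-\frac1T>\frac13 .\label{scales}
\end{equation}
Note that $\delta\le s\le\rho$. We first translate the condition $T<\tau_q(P)$ into estimates.

\begin{lemma}\label{mfd}
There are a linear map $\pi:\C^n\to\C^q$, a vector $e\in\ker\pi$ as in section 2, and, for all small $\rho$, holomorphic maps $\gamma=\gamma_\rho$ from the closed unit ball of $\C^q$ to $U$, such that $\gamma(0)\in bD$ and
\[
\pi(\gamma(w)-\gamma(0))=\rho w,\qquad\|\gamma-P\|_{C^1}\lesssim\rho,\qquad\|r\circ\gamma\|_{C^2}\lesssim\delta .
\]
\end{lemma}

\emph{Proof.} Let $P=0$. There are a germ $V$ and a nonempty open set of subspaces $S$ for which $V\cap S$ has a branch with contact ratio greater than $T$. For a dense set of surjective maps $\pi=(\pi_1,\dots,\pi_q)$, the kernel meets the tangent cone of $V$ only at $0$ and is not contained in the complex tangent space of $bD$. We choose such a $\pi$ so that
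\[
S_u=\{\pi_j=u_j\pi_1\text{ for }2\le j\le q\}
\]
belongs to our open set for all small $u\in\C^{q-1}$. (For $q=1$ there is no parameter $u$.) Then $\ker\pi$ contains a vector $e$ as required, $\pi|_V$ is a branched covering near $0$, and $|z|\lesssim|\pi z|$ on $V$.

Let $\Delta\not\equiv0$ be a holomorphic germ which vanishes on the branch locus. Write $\Delta(\xi,\xi u)=\xi^l\Delta_1(\xi,u)$ with $\Delta_1(0,\cdot)\not\equiv0$, and restrict $u$ to a small closed ball on which $\Delta_1(0,u)\ne0$. The covering is then unbranched over the points $(\xi,\xi u)$ with $\xi\neq0$ small, and a substitution $\xi=\sigma^d$ makes it trivial. Its sheets are bounded, so they extend across $\sigma=0$. We obtain finitely many holomorphic maps $c_i(\sigma,u)$ with
\[
\pi c_i(\sigma,u)=\sigma^d(1,u),\qquad|c_i(\sigma,u)|\approx|\sigma|^d,
\]
which parametrize all branches of $V\cap S_u$.

The sets $\{u:\nu(r\circ c_i(\cdot,u))\ge dT\}$ are closed and cover the ball. So one of them, belonging to $c=c_i$ say, has an interior point $u_0$. By Taylor's formula, near $(0,u_0)$ the function $r\circ c$ and its derivatives with respect to $\log\sigma$, $u$ and their conjugates are $O(|\sigma|^{dT})$. For a large constant $A$ and $|w|\le2$, define $(\sigma,u)$ as a holomorphic function of $w$ by $\sigma^d(1,u)=A\rho(1,u_0)+\rho w$. Then $\log\sigma$ and $u$ have bounded derivatives in $w$, and $\gamma(w)=c(\sigma,u)$ satisfies the three displayed conditions of the lemma. Finally we add the constant vector $r(\gamma(0))e$ to $\gamma$. By (\ref{r}) this preserves the conditions and puts $\gamma(0)$ on $bD$. $\blacksquare$\medskip

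We use this vector $e$ from now on. If $\Gamma$ is a holomorphic map into $U$ with $|d\Gamma|\lesssim\rho$, and $v=r\circ\Gamma$, then (\ref{tan}) shows that for unit vectors $X\in\C^q$
\begin{equation}
\sum v_{j\bar k}X_j\overline{X_k}=\cL^t(\Gamma;d\Gamma X)+O(\rho|\nabla v|).\label{pull}
\end{equation}
In particular,
\begin{equation}
\cL^t(\gamma;d\gamma X)\lesssim\delta .\label{null}
\end{equation}

The next lemma shows that $\gamma$ can be moved by a distance much larger than $\delta$. In $\C^2$ a related fact is contained in the normal form of Fornaess and Sibony [7].

\begin{lemma}\label{move}
There are constants $b>0$ and $C_0$ with the following property. For every $\zeta\in bD$ with $|\zeta-\gamma(0)|\le s$ there is a holomorphic function $h$ on $\{|w|\le b\}$ with $h(0)=0$ and $|h|\lesssim s$, such that
\[
\Gamma=\gamma-\gamma(0)+\zeta+he\quad\text{satisfies}\quad|r\circ\Gamma|\le C_0\delta .
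\]
\end{lemma}

\emph{Proof.} We use two standard facts. First, the square root of a nonnegative $C^2$ function is locally Lipschitz (Glaeser [11]). Thus, for $z,z'$ near $P$,
\begin{equation}
\cL^t(z';v)\lesssim\cL^t(z;v)+|z-z'|^2|v|^2.\label{gl}
\end{equation}
Second, if $v$ is real and $|\partial\db v|\le\varepsilon$ on a fixed ball, then on the ball of half the radius there is a holomorphic $H$ with $\|v-\re H\|_{C^1}\lesssim\varepsilon$. Indeed, the Poincar\'e lemma gives a real form $\beta=O(\varepsilon)$ with $d\beta=i\partial\db v$. Solve $\db f=\beta^{0,1}$ with $\|f\|_{L^2}\lesssim\varepsilon$. Then $v-2\im f$ is pluriharmonic, and interior estimates for the Laplacian bound $\im f$ in $C^1$.

Let $\varepsilon_k=\delta+\rho^ks$. On $\{|w|\le2^{-k}\}$ we construct maps $\Gamma^{(k)}=\gamma-\gamma(0)+\zeta+h_ke$ with
\[
h_k(0)=0,\qquad\|h_k\|_{C^1}\lesssim s,\qquad\|r\circ\Gamma^{(k)}\|_{C^1}\lesssim\varepsilon_k,
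\]
where the constants may depend on $k$. One can take $h_0=0$. Given $h_k$, let $v=r\circ\Gamma^{(k)}$. By (\ref{null}), (\ref{gl}) and (\ref{scales}),
\[
\cL^t(\Gamma^{(k)};d\Gamma^{(k)}X)=\cL^t(\Gamma^{(k)};d\gamma X)\lesssim\delta+s^2\rho^2=2\delta .
\]
Hence (\ref{pull}) gives $|\partial\db v|\lesssim\delta+\rho\varepsilon_k\lesssim\varepsilon_{k+1}$. On the next ball choose $H$ with $\|v-\re H\|_{C^1}\lesssim\varepsilon_{k+1}$. Since $v(0)=0$, we may assume $H(0)=0$, and then $\|H\|_{C^1}\lesssim\varepsilon_k$. Set $h_{k+1}=h_k+H$. By (\ref{r}),
\[
r\circ\Gamma^{(k+1)}=v-\re H+\int_0^1\big[dr(\Gamma^{(k)}+tHe)-dr(P)\big](He)\,dt .
\]
The bracket is $O(\rho)$ in $C^1$, so the right side is $O(\varepsilon_{k+1})$ in $C^1$. This completes the induction. We stop at the first integer $k\ge T$. $\blacksquare$

\section{The Interpolation Points}

We now combine Proposition \ref{peak} with Lemma \ref{move}. Let us write $\kappa=\kappa(P)$ and
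\[
x=x(z)=\pi(z-\gamma(0))\in\C^q .
\]

\begin{proposition}\label{int}
Let $0<\varepsilon<1$. There is $B$ such that for all small $\rho$ one can find an integer $J$ with
\begin{equation}
\rho^{-(2\kappa+1+T/2)+(\kappa+1)\varepsilon}\lesssim J\le\delta^{-n},\label{J}
\end{equation}
holomorphic maps $\Gamma_1,\dots,\Gamma_J:\{|w|\le b\}\to D$ with centers $p_j=\Gamma_j(0)$, and a subspace $\mathcal{G}\subset A^2(D)$ of dimension $J$, such that
\begin{gather}
x(\Gamma_j(w))=\rho w,\qquad dist(\Gamma_j(w),bD)\gtrsim\delta,\label{G}\\
\|g\|\le\delta^{-B}\max_j|g(p_j)|\quad\text{for }g\in\mathcal{G}.\label{I}
\end{gather}
\end{proposition}

\emph{Proof.} The form $\cL^t(P;\cdot)$ on $\C^n$ is nonnegative of rank $\kappa$. Any limit of $\rho^{-1}d\gamma_\rho(0)$ as $\rho\to0$ is a right inverse of $\pi$, and by (\ref{null}) its image lies in the null space of this form. The restriction of the form to $\ker\pi$ therefore also has rank $\kappa$. So there is a subspace $Y\subset\ker\pi$ of dimension $\kappa$ with $\cL^t(z;y)\gtrsim|y|^2$ for $y\in Y$ and $z$ near $P$.

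Let $\eta=\delta\rho^{-\varepsilon}$. Let $(y_j,t_j)$, $1\le j\le J$, run through the product of a lattice of mesh $\eta^{1/2}$ in $Y$ with the lattice $\eta\mathbb{Z}$, subject to $|y_j|,|t_j|\le cs$ for a small constant $c$. Then $J\approx(s/\eta)(s^2/\eta)^\kappa$, which gives (\ref{J}). Define
\[
z^{(j)}=\gamma(0)+y_j+it_je,\qquad\zeta^{(j)}=z^{(j)}+r(z^{(j)})e\in bD .
\]
One has $x(\zeta^{(j)})=0$ and $|\zeta^{(j)}-\gamma(0)|\le s$. Let $\Gamma_j$ be the map given by Lemma \ref{move} for $\zeta^{(j)}$, translated by $(C_0+1)\delta e$. Then $r\circ\Gamma_j\le-\delta$, and (\ref{G}) holds.

We claim that $|\Phi(\zeta^{(i)},p_j)|\gtrsim\eta$ for $i\ne j$. Note that $\zeta^{(i)}-p_j=y_i-y_j+\omega e$ with $\im\omega=t_i-t_j$. If $y_i\ne y_j$, the Levi form term in (\ref{range}) gives $|\Phi|\gtrsim|y_i-y_j|^2\ge\eta$. If $y_i=y_j$, then $\Phi=\omega\,\partial r(\zeta^{(i)})e+O(|\omega|^2)$, so that $|\Phi|\gtrsim|\omega|\ge\eta$.

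Choose $M$ with $\varepsilon M>nT$, and let $g_i=g_{\zeta^{(i)}}$ be given by Proposition \ref{peak}, with $a$ as in (\ref{scales}). Since $F(\zeta^{(i)},p_i)=O(\delta)$, one has $|g_i(p_i)|\gtrsim1$. For $i\ne j$, the claim and (\ref{F}) give $|g_i(p_j)|\lesssim\rho^{\varepsilon M}$. Since $J\rho^{\varepsilon M}\to0$, the matrix $(g_i(p_j))$ has a uniformly bounded inverse in the maximum norm. After increasing $B$, (\ref{I}) holds on the span $\mathcal{G}$ of $g_1,\dots,g_J$. $\blacksquare$

\section{The Solution $\db^{\ast}N_q\alpha$}

The power $\delta^{-B}$ in (\ref{I}) is harmless because of the following decay estimate. Its proof is the wave equation argument of Cheeger, Gromov and Taylor [4].

\begin{lemma}\label{decay}
Let $\lambda\ge1$. Suppose $\alpha\in L^2_{(0,q)}(D)$ is $\db$-closed, vanishes where $|x|>b\rho/4$, and satisfies $\Pi_\lambda\alpha=0$. Then for every $k$
\[
\|\db^{\ast}N_q\alpha\|_{L^2(D\cap\{|x|\ge b\rho/2\})}\le C_k(\rho\sqrt\lambda)^{-k}\|\alpha\| .
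\]
\end{lemma}

\emph{Proof.} The operator $\cD=\db+\db^{\ast}$ is self-adjoint on the direct sum of the spaces $L^2_{(0,l)}(D)$, $0\le l\le n$, and $\cD^2=\square$. If $\psi\in C^\infty(\overline D)$ is real, multiplication by $\exp\psi$ preserves the domain of $\cD$. Its commutator with $\cD$ is a multiplication operator, bounded pointwise by $C|\nabla\psi|\exp\psi$. Let $f_t=\exp(it\cD)f$. Differentiation in $t$ and Gronwall's lemma give
\[
\int_D|f_t|^2\exp\psi\le\exp(C|t|\sup|\nabla\psi|)\int_D|f|^2\exp\psi ,
\]
first for $f$ in the domain of $\cD$, and then for all $f$ by density. Take $\psi=A\psi_0$, where $\psi_0=0$ for $|x|\le b\rho/4$, $\psi_0=1$ for $|x|\ge b\rho/2$, and $|\nabla\psi_0|\lesssim1/\rho$. Letting $A\to\infty$ shows that $\exp(it\cD)\alpha=0$ on $\{|x|\ge b\rho/2\}$ for $|t|\le c\rho$.

Fix $\phi\in C^\infty(\mathbb{R})$ with $\phi(\xi)=1/\xi$ for $|\xi|\ge1$. Since $\phi$ and all its derivatives lie in $L^2$, the function $(1+|t|)^k\widehat\phi(t)$ is integrable for every $k$. The hypotheses on $\alpha$ imply
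\[
\db^{\ast}N_q\alpha=\cD N_q\alpha=\frac{\phi(\cD/\sqrt\lambda)\alpha}{\sqrt\lambda}=\frac1{2\pi\sqrt\lambda}\int\widehat\phi(t)\exp(it\cD/\sqrt\lambda)\alpha\,dt .
\]
On $\{|x|\ge b\rho/2\}$ only the range $|t|\ge c\rho\sqrt\lambda$ contributes, and the estimate follows. $\blacksquare$

\begin{proposition}\label{count}
With $\varepsilon$ and $J$ as in Proposition \ref{int}, one has $\cN_q(\rho^{-2-2\varepsilon})\ge J$ for all small $\rho$.
\end{proposition}

\emph{Proof.} Let $\lambda=\rho^{-2-2\varepsilon}$. Fix a smooth radial function $\chi\ge0$, $\chi\not\equiv0$, supported in $\{|w|<b/4\}$. For $g\in\mathcal{G}$ the form
\[
\alpha_g=\chi(x/\rho)\,g\,d\overline{x_1}\wedge\dots\wedge d\overline{x_q}
\]
is $\db$-closed, and $\|\alpha_g\|\lesssim\|g\|$. It is enough to show that the map $g\mapsto\Pi_\lambda\alpha_g$ is injective on $\mathcal{G}$.

Suppose $\Pi_\lambda\alpha_g=0$, and let $u=\db^{\ast}N_q\alpha_g$. Then $\db u=\alpha_g$ and $\db^{\ast}u=0$. So $u$ is smooth in $D$, and its coefficients are harmonic off the support of $\alpha_g$. By (\ref{G}), the mean value inequality, and Lemma \ref{decay},
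\[
|u(\Gamma_j(w))|\le C_k\delta^{-n}\rho^{\varepsilon k}\|g\|\quad\text{for }|w|=b .
\]
With $dw=dw_1\wedge\dots\wedge dw_q$, Stokes' theorem gives
\[
\int_{|w|<b}\Gamma_j^{\ast}\alpha_g\wedge dw=\int_{|w|=b}\Gamma_j^{\ast}u\wedge dw .
\]
Since $x\circ\Gamma_j=\rho w$ and $g\circ\Gamma_j$ is holomorphic, the left side is a fixed nonzero multiple of $\rho^qg(p_j)$. The right side is at most $C_k\rho^{q-1}\delta^{-n}\rho^{\varepsilon k}\|g\|$, because $|d\Gamma_j|\lesssim\rho$ by construction. Together with (\ref{I}) this yields
\[
\|g\|\le C_k\,\rho^{\varepsilon k-1}\delta^{-n-B}\|g\| .
\]
Fix $k$ with $\varepsilon k>1+(n+B)T$. For small $\rho$ it follows that $g=0$. $\blacksquare$

\section{The Hankel Operators $H_{\overline{z_j}}$}

In this section $q=1$. The cutoff $\chi$ is not available for Hankel operators with antiholomorphic symbols. We replace it by a trace computation of the kind used by Berger and Shaw [1].

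\begin{proposition}\label{hankel}
If $2\le p<\infty$ and $H_{\overline{z_j}}\in S_p$ for all $j$, then $p\ge2\kappa+1+T/2$.
\end{proposition}

\emph{Proof.} The operator $H=H_{\overline x}$ belongs to $S_p$ and does not depend on $\rho$. If $S$ denotes multiplication by $x$ on $A^2(D)$, then $\|Hg\|^2=\|Sg\|^2-\|S^{\ast}g\|^2$.

Let $c_l(g)\in\C^J$ be the vector of coefficients of $w^l$ in the functions $g\circ\Gamma_j$. Set
\[
V_l=\{g\in A^2(D):c_i(g)=0\text{ for }i<l\},\qquad W_l=V_l\ominus V_{l+1},
\]
and let $A_l:W_l\to W_{l+1}$ be $S$ followed by the orthogonal projection. By (\ref{G}) and (\ref{I}), each $c_l:W_l\to\C^J$ is an isomorphism, $c_{l+1}A_l=\rho c_l$, and $\|c_0^{-1}\|\le\delta^{-B}$. Cauchy's estimates and $J\le\delta^{-n}$ give $\|c_k\|\le\delta^{-2n}b^{-k}$ for small $\rho$. Hence all singular values of $A_{k-1}\cdots A_0=\rho^kc_k^{-1}c_0$ are at least $(b\rho)^k\delta^{B+2n}$.

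Take $k=\lceil\log(1/\delta)\rceil$. The last quantity is then at least $(c\rho)^k$ for a constant $c>0$. So $|\det A_l|\ge(c\rho)^J$ for some $l<k$, and therefore $\|A_l\|_{S_2}^2\ge Jc^2\rho^2$.

Let $\mathcal{P}$ be the projection onto $V_{l+1}^\perp$. This space has dimension at most $kJ$ and is invariant under $S^{\ast}$. It contains $W_l$ and is orthogonal to $W_{l+1}$. Consequently
\[
\|H\mathcal{P}\|_{S_2}^2=\|S\mathcal{P}\|_{S_2}^2-\|\mathcal{P}S\mathcal{P}\|_{S_2}^2=\|(I-\mathcal{P})S\mathcal{P}\|_{S_2}^2\ge Jc^2\rho^2 .
\]
By H\"older's inequality the left side is at most $(kJ)^{1-2/p}\|H\|_{S_p}^2$. Thus $J\lesssim k^{p/2}\rho^{-p}$. Compare this with (\ref{J}), and let first $\rho\to0$ and then $\varepsilon\to0$. $\blacksquare$

\section{The Extremal Domains}

Write $z=(z',z'')\in\C^q\times\C^{n-q}$, and let $m\ge2q+1$. In this section $D=\{r<0\}$, where
\[
r(z)=|z'|^{2m}+|z'|^2|z''|^2+|z''|^2-2\re z_n .
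\]
This function is plurisubharmonic and tends to $\infty$ as $|z|\to\infty$. Its only critical point is $(0,\dots,0,1)\in D$. So $D$ is a smoothly bounded pseudoconvex domain. One has $\kappa(0)=n-q-1$, and the variety $\{z''=0\}$ shows that $\tau_q(0)\ge2m$.

\begin{proposition}\label{ex}
On this domain $\cN_q(\lambda)=O(\lambda^{n-q+(m-1)/2+\varepsilon})$ for every $\varepsilon>0$.
\end{proposition}

\emph{Proof.} We use two consequences of the Morrey--Kohn--H\"ormander formula ([19], Chapter 2), valid for all $u$ in the domain of $Q$. The first is $\|\overline\nabla u\|^2\lesssim Q(u)$, where $\overline\nabla u$ is the collection of all $\overline{z_j}$-derivatives of the coefficients. The second is $\int_D\theta|u|^2\lesssim Q(u)$, whenever $\theta\ge0$ is a lower bound for the complex Hessian of some $\psi\in C^2(\overline D)$ with $0\le\psi\le1$.

Let $E$ be large, and set
\[
\mu(z)=|z'|^{2m-2}+|z''|^2,\qquad G=\{z\in D:|z|\ge E^{-1/2},\ \mu\le E|r|\}.
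\]

\emph{Step 1. The complement of $G$.} The complex Hessian of $r$ is $\gtrsim\mu$. For dyadic $t$, the function $\psi=\exp(Er/t)$ therefore has Hessian $\gtrsim E$ on $\{t\le\mu\le2t,\ E|r|\le\mu\}$. Since $\mu\gtrsim E^{1-m}$ for $|z|\ge E^{-1/2}$, only $O(\log E)$ values of $t$ are needed there. For $|z|\le E^{-1/2}$ we use $\psi=\log(1+E|z|^2)/(C\log E)$. Altogether,
\begin{equation}
\int_{D\setminus G}|u|^2\lesssim\frac{\log E}{E}\,Q(u).\label{out}
\end{equation}

\emph{Step 2. A covering of $G$.} Consider the Hermitian norms
\[
\|v\|_z^2=E|v|^2+\frac{|v''|^2}{|r(z)|}+\frac{|\partial r(z)v|^2}{r(z)^2}.
\]
The second derivatives of $r$ are $O(\mu)$ in $(z',z')$, $O(\mu^{1/2})$ in $(z',z'')$, and $O(1)$ in $(z'',z'')$. If $z\in G$ and $\|y-z\|_z\le1$, then $\mu(y)+E^{1-m}\lesssim E|r(z)|$. Hence
\[
|d^2r(y)(v,\widetilde v)|\lesssim|r(z)|\,\|v\|_z\|\widetilde v\|_z .
\]
So for a small constant $c$ and $\|y-z\|_z\le c$, one has $y\in D$ and $|r(y)|\approx|r(z)|$, and the norms at $y$ and $z$ agree up to a factor 2.

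Choose a maximal family of disjoint ellipsoids $\{\|y-z\|_z<c/20\}$ with centers $z\in G$. The concentric ellipsoids $B_i$ of radius $c/2$ cover $G$. By comparing volumes, their doubles $2B_i$ have bounded overlap. The number of the $B_i$ is $\lesssim\int_{G'}\Theta\,dV$, where $\Theta(z)$ is the determinant of $\|\cdot\|_z^2$ and
\[
G'=\{z\in D:\mu+E^{1-m}\le CE|r|\}.
\]
On $G'$ one has $|\nabla_{z'}r|^2/E\lesssim\mu/E\lesssim\min(|r|,1/E)$, and therefore
\[
\Theta\lesssim E^q(E+|r|^{-1})^{n-q-1}(E+r^{-2}).
\]
The region $|r|\ge1/E$ contributes $O(E^n)$ to the integral. For dyadic $t$ with $E^{-m}\lesssim t\le1/E$, the part of $G'$ where $|r|\approx t$ has volume $\lesssim t\,(Et)^{q/(m-1)}(Et)^{n-q-1/2}$. To see this, use $r$ in place of $\re z_n$ as a coordinate near $0$. Since $m-1\ge2q$, the contribution of this part is
\[
\lesssim E^n(Et)^{q/(m-1)-1/2}\lesssim E^{n-q+(m-1)/2}.
\]
So there are $O(E^{n-q+(m-1)/2}\log E)$ ellipsoids $B_i$.

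\emph{Step 3. Local approximation.} Let $B$ be the unit ball, and let $f\in L^2(2B)$ be orthogonal on $B$ to the holomorphic polynomials of degree $\le d$. Then
\[
\|f\|_{L^2(B)}\le2^{-d}\|f\|_{L^2(2B)}+C\|\db f\|_{L^2(2B)}.
\]
This follows by subtracting from $f$ an $L^2$ solution of the $\db$-equation on $2B$, and approximating the holomorphic remainder by its Taylor polynomial. We transfer the inequality to each $B_i$ by a complex affine map, noting that the axes of $B_i$ are $O(E^{-1/2})$. If all coefficients of $u$ satisfy the orthogonality conditions on all $B_i$, summation gives
\[
\int_G|u|^2\lesssim4^{-d}\|u\|^2+E^{-1}Q(u).
\]
Fix $d$ large and add (\ref{out}). It follows that $Q(u)\gtrsim(E/\log E)\|u\|^2$ on a subspace of codimension $O(E^{n-q+(m-1)/2}\log E)$. The min-max principle completes the proof. $\blacksquare$

\section{Proof of the Main Theorem}

We begin with 2). On forms with compact support in $D$, $Q$ is a constant multiple of the Dirichlet integral. Weyl's law and the min-max principle thus give $\cN_q(\lambda)\gtrsim\lambda^n$ for large $\lambda$. This settles the case $\tau_q(P)\le6$, since either $\kappa(P)\le n-2$, or else $P$ is strictly pseudoconvex and $\tau_q(P)=2$.

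If $\tau_q(P)>6$, choose $T$ with $6<T<\tau_q(P)$. Proposition \ref{count} and (\ref{J}) hold for all small $\rho$. Hence
\[
\liminf_{\lambda\to\infty}\frac{\log\cN_q(\lambda)}{\log\lambda}\ge\frac{2\kappa+1+T/2-(\kappa+1)\varepsilon}{2+2\varepsilon}.
\]
Letting $\varepsilon\to0$ and $T\to\tau_q(P)$ proves 2).

By 2), polynomial growth of $\cN_q$ implies finite $q$-type. Conversely, finite $q$-type gives Catlin's subelliptic estimate [3], and hence $\cN_q(\lambda)=O(\lambda^{n/\varepsilon})$. This proves 1).

For the domain in section 7, part 2) and Proposition \ref{ex} give
\[
n-q-1+\frac{\tau_q(0)+2}{4}\le\liminf_{\lambda\to\infty}\frac{\log\cN_q(\lambda)}{\log\lambda}\le n-q-1+\frac{2m+2}{4}.
\]
Since $\tau_q(0)\ge2m$, equality holds throughout. This proves 3).

Finally we consider the Hankel operators. If they all belong to some $S_p$, we may assume $p\ge2$, and Proposition \ref{hankel} shows that $\tau_1(P)\le\max(6,2p)$ for every $P$. Conversely, if $bD$ is of finite type, then $N_1$ belongs to some $S_p$ by 1). Since $H_{\overline{z_j}}g=\db^{\ast}N_1(g\,d\overline{z_j})$, one has
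\[
\|H_{\overline{z_j}}g\|^2=\big(N_1(g\,d\overline{z_j}),\,g\,d\overline{z_j}\big),
\]
and therefore $H_{\overline{z_j}}\in S_{2p}$. $\blacksquare$

\begin{thebibliography}{99}

\bibitem{1} Berger, C. A., and Shaw, B. I.: Selfcommutators of multicyclic hyponormal operators are always trace class. \textit{Bull. Amer. Math. Soc.} \textbf{79} (1973), 1193--1199.

\bibitem{2} Catlin, D.: Necessary conditions for subellipticity of the $\db$-Neumann problem. \textit{Ann. Math.} \textbf{117} (1983), 147--171.

\bibitem{3} Catlin, D.: Subelliptic estimates for the $\db$-Neumann problem on pseudoconvex domains. \textit{Ann. Math.} \textbf{126} (1987), 131--191.

\bibitem{4} Cheeger, J., Gromov, M., and Taylor, M.: Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds. \textit{J. Diff. Geometry} \textbf{17} (1982), 15--53.

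\bibitem{5} D'Angelo, J. P.: Real hypersurfaces, orders of contact, and applications. \textit{Ann. Math.} \textbf{115} (1982), 615--637.

\bibitem{6} Du, Y.-H.: Failure of bounded $\db$-solvability on pseudoconvex domains of finite type. \textit{arXiv:2611.03127} (2026).

\bibitem{7} Fornaess, J. E., and Sibony, N.: Construction of P.S.H. functions on weakly pseudoconvex domains. \textit{Duke Math. J.} \textbf{58} (1989), 633--655.

\bibitem{8} Fu, S.: Hearing the type of a domain in $\C^2$ with the $\db$-Neumann Laplacian. \textit{Adv. Math.} \textbf{219} (2008), 568--603.

\bibitem{9} Fu, S.: Positivity of the $\db$-Neumann Laplacian. In: \textit{Complex Analysis}, Trends Math., Birkh\"auser 2010, 145--158. See also [10].

\bibitem{10} Fu, S.: Hearing pseudoconvexity with the Kohn Laplacian. \textit{Math. Ann.} \textbf{331} (2005), 475--485.

\bibitem{11} Glaeser, G.: Racine carr\'ee d'une fonction diff\'erentiable. \textit{Ann. Inst. Fourier} \textbf{13} (1963), 203--210. See also [12], section 7.7.

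\bibitem{12} H\"ormander, L.: \textit{The Analysis of Linear Partial Differential Operators I.} Springer Verlag 1983.

\bibitem{13} H\"ormander, L.: $L^2$ estimates and existence theorems for the $\db$ operator. \textit{Acta Math.} \textbf{113} (1965), 89--152.

\bibitem{14} Kohn, J. J., and Nirenberg, L.: A pseudoconvex domain not admitting a holomorphic support function. \textit{Math. Ann.} \textbf{201} (1973), 265--268.

\bibitem{15} Krantz, S. G., Li, S.-Y., and Rochberg, R.: The effect of boundary geometry on Hankel operators belonging to the trace ideals of Bergman spaces. \textit{Integral Equations Operator Theory} \textbf{28} (1997), 196--213.

\bibitem{16} M\'etivier, G.: Spectral asymptotics for the $\db$-Neumann problem. \textit{Duke Math. J.} \textbf{48} (1981), 779--806.

\bibitem{17} Range, R. M.: An integral kernel for weakly pseudoconvex domains. \textit{Math. Ann.} \textbf{356} (2013), 793--808; \textit{arXiv:1202.0251}.

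\bibitem{18} Range, R. M.: A pointwise a-priori estimate for the $\db$-Neumann problem on weakly pseudoconvex domains. \textit{arXiv:1106.3132}.

\bibitem{19} Straube, E. J.: \textit{Lectures on the $L^2$-Sobolev Theory of the $\db$-Neumann Problem.} European Math. Soc., Z\"urich 2010.

\end{thebibliography}

\end{document}
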